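\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\ensuremath{\mathrm{C}^*}}
\newcommand{\Cr}{\mathrm{C}^*_r}
\newcommand{\Zo}{{\mathcal{Z}_0}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Ot}{\mathcal{O}_2}
\newcommand{\R}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\newcommand{\mt}{\otimes_{\max}}

\title[Homotopy rigidity for stabilised group $\C$-algebras]{A homotopy rigidity theorem for stabilised group $\C$-algebras}
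\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that ICC hyperbolic groups have stably isomorphic von Neumann algebras whenever their reduced $\C$-algebras become isomorphic after tensoring with a simple nuclear $\C$-algebra, such as $\Zo$ or $\Ot$.
For groups with property (T), a homotopy equivalence suffices.
We also obtain a separable, simple, purely infinite $\C$-algebra that is not isomorphic to its opposite.
\end{abstract}

\maketitle

\renewcommand*{\thetheorem}{\Alph{theorem}}

\section*{Introduction}

Homotopy rigidity is a form of classification for nuclear $\C$-algebras that does not depend on the Universal Coefficient Theorem.
Homotopy equivalent unital Kirchberg algebras are isomorphic \cite{KP00, Phi00}.
Schafhauser proved the same for unital, simple, separable, nuclear, $\mathcal Z$-stable $\C$-algebras whose projections separate traces \cite{Sch24}.
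Castillejos, Debets and Szab\'o treated trace-preserving homotopy equivalences of simple, separable, nuclear, $\Zo$-stable $\C$-algebras \cite{CDS25}.

These results rest on the uniqueness of certain stabilisations in the amenable setting.
Every unital, simple, separable, nuclear $\C$-algebra $A$ satisfies $A\otimes\Ot\cong\Ot$.
In the finite case, Connes' theorem \cite{Con76} and the classification of tensor products with the Razak--Jacelon algebra $\W$ \cite{EGLN20} play a similar role.
Any attempt to go beyond nuclearity therefore has to ask what such a stabilisation retains, and how much of that is homotopy invariant.
The algebra $A\otimes\Ot$ has no traces and is $KK$-equivalent to zero, so the usual invariants say nothing.
Information can certainly be lost: Nawata recently showed that neither $\Cr(\mathbb F_n)\otimes\W$ nor $\Cr(\mathbb F_n)\otimes\Ot$ depends on the integer $n\geq 2$ \cite{Naw26}.

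We prove that, for hyperbolic groups, the group von Neumann algebra survives every such stabilisation.
Under property (T) it even survives in the homotopy type.
Below, $\R$ is the hyperfinite $\mathrm{II}_1$ factor, and two $\mathrm{II}_1$ factors are \emph{stably isomorphic} if one is isomorphic to an amplification of the other.

\begin{theorem}\label{thm:A}
Let $\Gamma$ be an ICC hyperbolic group, let $\Lambda$ be a countable group, and let $D$ and $E$ be nonzero, simple, separable, nuclear $\C$-algebras.
\begin{enumerate}[(i)]
\item If $\Cr(\Gamma)\otimes D\cong\Cr(\Lambda)\otimes E$, then $L(\Lambda)$ is stably isomorphic to $L(\Gamma)$ or to $L(\Gamma)\vt\R$. The first alternative holds if $\Lambda$ is not inner amenable, for instance if it is ICC and hyperbolic.
\item Suppose that $\Lambda$ is also ICC and hyperbolic, and that both groups have property \textup{(T)}. If $\Cr(\Gamma)\otimes D$ and $\Cr(\Lambda)\otimes E$ are homotopy equivalent, then $L(\Gamma)$ and $L(\Lambda)$ are stably isomorphic.
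\end{enumerate}
\end{theorem}

For $\Zo$-stabilisations, hyperbolicity can be dropped.
By the \emph{canonical trace} of $\Cr(\Gamma)\otimes\Zo$ we mean the product of the canonical group trace and the unique tracial state of $\Zo$.

\begin{theorem}\label{thm:B}
Let $\Gamma$ and $\Lambda$ be ICC groups with property \textup{(T)}.
Suppose that there are $^*$-homomorphisms between $\Cr(\Gamma)\otimes\Zo$ and $\Cr(\Lambda)\otimes\Zo$ that are mutually inverse up to homotopy and preserve the canonical traces up to scalars.
Then $L(\Gamma)$ and $L(\Lambda)$ are stably isomorphic.
If $\Gamma$ is one of the $\mathrm W^*$-superrigid groups of \cite{CIOS23}, then $\Gamma\cong\Lambda$, and so the two $\C$-algebras are isomorphic.
\end{theorem}

The homotopies themselves need not preserve any trace.
The condition on the two maps is automatic when both groups have trivial amenable radical, because the traces are then unique \cite{BKKO17}.

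The next result shows that property (T) cannot be omitted from Theorem~\ref{thm:A}(ii), and that homotopy rigidity for Kirchberg algebras fails if nuclearity is weakened to exactness.
Its last part gives a purely infinite counterpart to the stably finite examples of Phillips and Phillips--Viola \cite{Phi04, PV13}.

\begin{theorem}\label{thm:C}
\leavevmode
\begin{enumerate}[(i)]
\item If $\Gamma$ is a direct product of $k\geq1$ nonabelian free groups of finite rank, then $\Cr(\Gamma)\otimes\Ot$ is homotopy equivalent to $\Ot$. Two such algebras are isomorphic if and only if the numbers $k$ agree.
\item For $n\geq2$, let $\Gamma_n$ be a torsion-free cocompact lattice in $\mathrm{Sp}(n,1)$. The algebras $\Cr(\Gamma_n)\otimes\Ot$ have pairwise distinct homotopy types.
\item There is a unital, separable, simple, purely infinite, $\Ot$-stable $\C$-algebra that is not isomorphic to its opposite algebra.
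\end{enumerate}
\end{theorem}

The ``if'' statement in (i) is Nawata's theorem.

When $D$ and $E$ have tracial states, Theorem~\ref{thm:A}(i) is close to Popa's uniqueness theorem for McDuff decompositions \cite{Pop07}.
The difficulty is to locate the group factor when there is no trace.
We use states that are invariant under conjugation by the group, and move them between representations with a theorem of Haagerup on weak expectations.
The principle that property (T) prevents deformations of homomorphisms into $\mathrm{II}_1$ factors goes back to Connes \cite{Con80} and Popa \cite{Pop86}.
The use of Kazhdan projections in maximal tensor products goes back to Skandalis \cite{Ska88}.

We do not prove the converse of Theorem~\ref{thm:A}(i), and in Theorem~\ref{thm:A}(ii) we do not obtain an isomorphism of the $\C$-algebras; see Remark~\ref{rem:final}.

\numberwithin{theorem}{section}

\section{Preliminaries}

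\subsection{Notation}

Groups are discrete, and ICC groups are countably infinite.
The letters $M$ and $N$ denote $\mathrm{II}_1$ factors with separable predual and tracial states $\tau_M$ and $\tau_N$.
Amplifications are written $N^t$.
The letters $D$ and $E$ always denote nonzero, simple, separable, nuclear $\C$-algebras, which need not be unital.
We write $\otimes$, $\mt$ and $\vt$ for the minimal, maximal and von Neumann tensor products.
The abbreviations ucp and cpc stand for unital and contractive completely positive maps.
A homotopy is a point-norm continuous path of $^*$-homomorphisms.

Let $C$ be a unital $\C$-algebra, and let $\mu$ be a $^*$-homomorphism from $C\otimes D$ into a von Neumann algebra.
If $(d_j)$ is an approximate unit of $D$, then the $^*$-strong limits
\[
\mu_C(c):=\lim_j\mu(c\otimes d_j),\qquad c\in C,
\]
define a $^*$-homomorphism whose range commutes with $\mu(1\otimes D)$.
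We have $\mu(c\otimes d)=\mu_C(c)\mu(1\otimes d)$, and $\mu_C(1)$ is the support projection of $\mu$.

\begin{lemma}\label{lem:kernel}
In this situation, $\ker\mu=(\ker\mu_C)\otimes D$.
\end{lemma}

\begin{proof}
As $D$ is exact, we may divide by $\ker\mu_C$ and assume that $\mu_C$ is injective.
If $\ker\mu\neq0$, then it contains a nonzero elementary tensor $c\otimes d$ by Kirchberg's slice lemma \cite[Lemma 4.1.9]{Ror02}.
Since $D$ is simple, it contains $c\otimes D$.
This gives $\mu_C(c)=0$, a contradiction.
\end{proof}

\subsection{Haagerup's theorem on weak expectations}

\begin{definition}
A \emph{model} of $M$ is a separable, weakly dense $\C$-subalgebra $A\subset M$ containing the unit.
We say that
\begin{enumerate}[(i)]
\item $A$ is \emph{monotracial} if $\tau_M|_A$ is its only tracial state;
\item $A$ is \emph{weakly complemented} if the inclusion $A\to A^{**}$ extends to a ucp map $M\to A^{**}$;
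\item $A$ has \emph{spectral gap} if there are a finite set $S\subset\mathcal U(A)$ and $c>0$ with $\sum_{u\in S}\|u\xi u^*-\xi\|^2\geq c\|\xi\|^2$ for all $\xi\in L^2(M)\ominus\mathbb C1$.
\end{enumerate}
\end{definition}

Condition (ii) is Kirchberg's relative weak injectivity \cite{Kir93}.
It implies that every unital representation $\pi$ of $A$ extends to a ucp map $M\to\pi(A)''$.
It can be verified by the following result.

\begin{theorem}[{Haagerup; see \cite[Chapter 23]{Pis20}}]\label{thm:Haagerup}
Let $A\subset C$ be a unital inclusion of $\C$-algebras.
If the inclusion $A\to A^{**}$ extends to a completely bounded map $C\to A^{**}$, then it extends to a ucp map $C\to A^{**}$.
\end{theorem}

\begin{example}\label{ex:groups}
Let $\Gamma$ be an ICC group, so that $\Cr(\Gamma)$ is a model of $L(\Gamma)$.
It has spectral gap if $\Gamma$ is not inner amenable.

If $\Gamma$ is weakly amenable, there are finitely supported Fourier multipliers $L(\Gamma)\to\Cr(\Gamma)$ with uniformly bounded cb-norms that converge pointwise to the identity on $\Cr(\Gamma)$.
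Applying Theorem~\ref{thm:Haagerup} to a point-weak$^*$ cluster point $L(\Gamma)\to\Cr(\Gamma)^{**}$ gives the known fact that $\Cr(\Gamma)$ is weakly complemented; compare \cite{Oza04}.

An ICC hyperbolic group is weakly amenable \cite{Oza08}.
It is not inner amenable, and its reduced $\C$-algebra is simple and monotracial \cite{DGO17}.
Thus all three conditions hold for such groups.
\end{example}

We also record a standard consequence of the existence of an invariant state.

\begin{lemma}\label{lem:Day}
Let $P$ be a von Neumann algebra with a faithful normal semifinite trace $\Tr$, and let $G\subset\mathcal U(P)$ be a subgroup.
\begin{enumerate}[(i)]
\item If $P$ has a state invariant under conjugation by $G$, then there is a net of unit vectors $\eta_i\in L^2(P,\Tr)$ with $\|u\eta_i-\eta_iu\|\to0$ for all $u\in G$.
\item If a nonzero vector $\eta\in L^2(P,\Tr)$ commutes with $G$, then $G'\cap P$ contains a nonzero projection of finite trace.
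\end{enumerate}
In particular, if $G$ has property \textup{(T)}, then the hypothesis of \textup{(i)} implies the conclusion of \textup{(ii)}.
\end{lemma}

\begin{proof}
For (i), approximate the state weak$^*$ by normal states.
Day's convexity argument gives positive $h_i\in L^1(P,\Tr)$ of trace one with $\|uh_iu^*-h_i\|_1\to0$ for $u\in G$.
By the Powers--St\o rmer inequality we can take $\eta_i=h_i^{1/2}$.
For (ii), take the spectral projection $1_{(\varepsilon,\infty)}(\eta^*\eta)$ for small $\varepsilon>0$.
\end{proof}

\subsection{Bimodules}

For a unital $\C$-algebra $A$, an \emph{$A$--$N$ bimodule} is a Hilbert space with a unital representation of $A$ and a commuting normal unital right action of $N$.
We say that $X$ is \emph{weakly contained} in $Y$ if every element of $A\mt N^{\op}$ that acts as zero on $Y$ acts as zero on $X$.

For an $M$--$N$ bimodule we require both actions to be normal.
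We call it \emph{right finite} if it has the form
\[
K_\theta=f\big(\mathbb C^n\otimes L^2(N)\big),
\]
where $f\in M_n(N)$ is a projection and the left action is given by a normal unital $^*$-homomorphism $\theta\colon M\to fM_n(N)f$.
Equivalently, its dimension as a right $N$-module is finite.
Connes' tensor product of right finite bimodules corresponds to composition of the amplified $^*$-homomorphisms.

\begin{lemma}\label{lem:inverse}
Let $K$ be a nonzero right finite $M$--$N$ bimodule and $L$ a nonzero right finite $N$--$M$ bimodule.
If $K\otimes_NL$ is a multiple of $L^2(M)$, then $M$ and $N$ are stably isomorphic.
\end{lemma}

\begin{proof}
Let $\theta\colon M\to N^s$ and $\sigma\colon N\to M^t$ define $K$ and $L$.
The hypothesis says that $M^{st}$ can be identified with $M\otimes M_k$ in such a way that $\sigma^s\circ\theta$ becomes $x\mapsto x\otimes1$.
Thus $\sigma^s(N^s)$ is a factor between $M\otimes1$ and $M\otimes M_k$.
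By the splitting theorem of \cite{GK96}, it equals $M\otimes F$ for a subfactor $F\subset M_k$.
Hence $N^s$ is isomorphic to a matrix algebra over $M$.
\end{proof}

\section{The main results}

Throughout this section, $A\subset M$ and $B\subset N$ are models.
We fix nondegenerate representations $D\subset\BB(H)$ and $E\subset\BB(H')$ on separable Hilbert spaces, to be specified when it matters.
This gives inclusions
\[
A\otimes D\subset\cM:=M\vt\BB(H),\qquad B\otimes E\subset\cN:=N\vt\BB(H').
\]
We regard a $^*$-homomorphism $\varphi\colon A\otimes D\to B\otimes E$ as a map into $\cN$, and put
\[
q_\varphi:=\varphi_A(1)\in\cN,\qquad X_\varphi:=q_\varphi\big(L^2(N)\otimes H'\big).
\]
Then $X_\varphi$ is an $A$--$N$ bimodule with left action $\varphi_A$, and it carries a commuting nondegenerate representation of $D$.
The same notation is used for maps in the other direction and for endomorphisms.

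The first lemma replaces the missing trace.
It moves an invariant state from an arbitrary representation of $B\otimes E$ to $\cN$.

\begin{lemma}\label{lem:transfer}
Let $\varphi\colon A\otimes D\to B\otimes E$ be a $^*$-homomorphism and $G\subset\mathcal U(A)$ a subgroup.
Let $\mu\colon B\otimes E\to\BB(Y)$ be a nondegenerate representation such that $\mu_B$ extends to a ucp map $\Theta_0\colon N\to\mu_B(B)''$.
Put $v_g=(\mu\circ\varphi)_A(g)$, and suppose that a unit vector $\xi\in Y$ satisfies
\begin{equation}\label{eq:invariant}
\langle xv_g^*\xi,v_g^*\xi\rangle=\langle x\xi,\xi\rangle,\qquad x\in\mu(B\otimes E)'',\ g\in G.
\end{equation}
Then $q_\varphi\cN q_\varphi$ has a state that is invariant under conjugation by $\varphi_A(G)$.
\end{lemma}

Note that $\Theta_0$ exists for every $\mu$ when $B$ is weakly complemented.

\begin{proof}
We first extend $\mu$ to $\cN$.
By nuclearity and Arveson's theorem, there are cpc maps $\alpha_i\colon\BB(H')\to M_{k_i}$ and $\beta_i\colon M_{k_i}\to E$ with $\beta_i\alpha_i(e)\to e$ for $e\in E$.
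The formula
\[
(\nu\otimes\id)\big((\id\otimes\alpha_i)(x)\big)=\alpha_i\big((\nu\otimes\id)(x)\big),\qquad\nu\in N_*,\ x\in\cN,
\]
defines a cpc map $\id\otimes\alpha_i\colon\cN\to N\otimes M_{k_i}$, whether or not $\alpha_i$ is normal.
Since $\Theta_0(N)$ commutes with $\mu(1\otimes E)$, the map
\[
N\otimes M_{k_i}\to\mu(B\otimes E)'',\qquad y\otimes z\mapsto\Theta_0(y)\,\mu(1\otimes\beta_i(z)),
\]
is also cpc.
Let $\Theta\colon\cN\to\mu(B\otimes E)''$ be a point-weak$^*$ cluster point of the composites.
It is cpc and agrees with $\mu$ on $B\otimes E$.
In particular, $B\otimes E$ lies in its multiplicative domain.

Put $\omega(x)=\langle\Theta(x)\xi,\xi\rangle$ and $h_j=\varphi(1\otimes d_j)$, where $(d_j)$ is an approximate unit of $D$.
Taking $g=1$ and $x=1$ in \eqref{eq:invariant} gives $v_1\xi=\xi$, so $\omega(h_j)\to1$.
Thus $\omega$ is a state with $\omega(q_\varphi)=1$.
By the Cauchy--Schwarz inequality, $\omega(x)=\lim_j\omega(h_jxh_j)$ for all $x\in\cN$.
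For $g\in G$ we obtain
\begin{align*}
\omega\big(\varphi_A(g)x\varphi_A(g)^*\big)
&=\lim_j\omega\big(\varphi(g\otimes d_j)\,x\,\varphi(g\otimes d_j)^*\big)\\
&=\lim_j\big\langle\Theta(x)\,\mu\varphi(g\otimes d_j)^*\xi,\ \mu\varphi(g\otimes d_j)^*\xi\big\rangle\\
&=\langle\Theta(x)v_g^*\xi,v_g^*\xi\rangle\overset{\eqref{eq:invariant}}{=}\omega(x).\qedhere
\end{align*}
\end{proof}

We can now treat isomorphisms.
The idea is to apply the lemma in both directions, which shows that $L^2(\cM)$ and $L^2(\cN)$ are weakly equivalent over the given $\C$-algebra.
Spectral gap then turns almost central vectors into central ones.

\begin{theorem}\label{thm:iso}
Let $A\subset M$ and $B\subset N$ be monotracial, weakly complemented models, and suppose that $A$ has spectral gap.
If $A\otimes D\cong B\otimes E$, then $N$ is stably isomorphic to $M$ or to $M\vt\R$.
If $N$ is full, then it is stably isomorphic to $M$.
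\end{theorem}

\begin{proof}
Choose the representations on $H$ and $H'$ to be irreducible, and let $\varphi\colon A\otimes D\to B\otimes E$ be an isomorphism.
Then $q_\varphi=1$, and the range of $\varphi$ is weakly dense in $\cN$.
The algebra
\[
\mathcal C:=(A\otimes D)\mt(A\otimes D)^{\op}=(A\mt A^{\op})\otimes(D\otimes D^{\op})
\]
acts by left and right multiplication on $L^2(\cM,\Tr)$ and, through $\varphi$, on $L^2(\cN,\Tr)$.
Call these representations $\pi$ and $\rho$.
Since $D\otimes D^{\op}$ is simple and nuclear, Lemma~\ref{lem:kernel} gives
\begin{equation}\label{eq:kernels}
\ker\pi=I\otimes(D\otimes D^{\op}),\qquad\ker\rho=J\otimes(D\otimes D^{\op}).
\end{equation}
Here $I$ is the kernel of $A\mt A^{\op}$ acting on $L^2(M)$, and $J$ is its kernel when it acts on $L^2(\cN,\Tr)$ through $\varphi_A$.

We claim that $J\subset I$.
Apply Lemma~\ref{lem:transfer} with $G=\mathcal U(A)$, with $\mu=\varphi^{-1}$ acting on $L^2(M)\otimes H$, and with $\xi=1\otimes\zeta$ for a unit vector $\zeta\in H$.
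Condition \eqref{eq:invariant} holds because $\tau_M$ is a trace.
By Lemma~\ref{lem:Day}(i), there are unit vectors $\eta_i\in L^2(\cN,\Tr)$ with
\[
\|\varphi_A(a)\eta_i-\eta_i\varphi_A(a)\|\to0,\qquad a\in A.
\]
Let $\omega$ be a weak$^*$ cluster point of the associated vector states on $A\mt A^{\op}$.
Then $\omega$ vanishes on $J$, its restriction to $A$ is tracial, and $\omega(a\otimes b^{\op})=\omega(ab\otimes1)$.
As $A$ is monotracial, $\omega(a\otimes b^{\op})=\tau_M(ab)$.
So the GNS representation of $\omega$ is $L^2(M)$, and the claim follows.

By \eqref{eq:kernels}, we have $\ker\rho\subset\ker\pi$.
The same argument applied to $\varphi^{-1}$ gives the reverse inclusion.
Hence $I=J$.

Let $S\subset\mathcal U(A)$ witness the spectral gap, and put
\[
\Delta=\sum_{u\in S}\big|u\otimes(u^*)^{\op}-1\big|^2\in A\mt A^{\op}.
\]
There is a continuous function $\chi$ such that $\chi(\Delta)$ acts on $L^2(M)$ as the projection onto $\mathbb C1$.
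Therefore
\[
\chi(\Delta)\notin I,\qquad(a\otimes1-1\otimes a^{\op})\chi(\Delta)\in I\quad(a\in A).
\]
Since $I=J$, the range of $\chi(\Delta)$ on $L^2(\cN,\Tr)$ is nonzero and consists of vectors commuting with $\varphi_A(A)$.
By Lemma~\ref{lem:Day}(ii), the algebra $P:=\varphi_A(A)'\cap\cN$ contains a nonzero projection $e$ of finite trace.

The algebra $P$ contains $\varphi(1\otimes D)$, so $\varphi_A(A)$ and $P$ together generate $\cN$.
It follows that $P$ is a factor, and that $e\cN e$ is generated by the commuting algebras $\varphi_A(A)''e$ and $ePe$.
The first of these is isomorphic to $M$, because $A$ is monotracial.
Commuting subfactors of a finite factor generate their tensor product, so
\begin{equation}\label{eq:splitting}
N^{t}\cong e\cN e\cong M\vt ePe,\qquad t=\Tr(e).
\end{equation}

It remains to identify $ePe$.
Choose partial isometries $w_j\in P$ with $w_j^*w_j\leq e$ and $\sum_jw_jw_j^*=1$.
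They amplify \eqref{eq:splitting} to an isomorphism $\cN\cong M\vt P$ that sends $\varphi_A(a)x$ to $a\otimes x$ for $a\in A$ and $x\in P$.
Since the range of $\varphi$ is weakly dense, we get $M\vt P=M\vt\varphi(1\otimes D)''$, and hence $P=\varphi(1\otimes D)''$.
This factor is injective because $D$ is nuclear.
By Connes' theorem \cite{Con76}, $ePe$ is a matrix algebra or $\R$.
In the second case $N^t$ is a McDuff factor, so $N$ is not full.
\end{proof}

We turn to homotopy equivalences.
We need to know how the bimodules $X_\varphi$ behave under composition and under homotopy.

\begin{lemma}\label{lem:composition}
Let $\varphi\colon A\otimes D\to B\otimes E$ and $\psi\colon B\otimes E\to A\otimes D$ be $^*$-homomorphisms.
Let $K$ be an $M$--$N$ bimodule that embeds into $X_\varphi$ as an $A$--$N$ bimodule, and let $L$ be an $N$--$M$ bimodule that embeds into $X_\psi$ as a $B$--$M$ bimodule.
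Then $K\otimes_NL$ is weakly contained in $X_{\psi\varphi}$ as an $A$--$M$ bimodule.
\end{lemma}

\begin{proof}
The algebra $(B\otimes E)\mt M^{\op}=(B\mt M^{\op})\otimes E$ acts on $X_\psi$ through $\psi$, and on $L\otimes H'$ by the tensor product representation.
By Lemma~\ref{lem:kernel} and the inclusion $L\subset X_\psi$, the kernel of the first representation is contained in the kernel of the second.

Suppose that $x\in A\mt M^{\op}$ acts as zero on $X_{\psi\varphi}$, and let $d\in D$.
Then $(\varphi\otimes\id)(x\otimes d)$ acts as zero on $X_\psi$, and hence on
\[
L\otimes H'\cong\big(L^2(N)\otimes H'\big)\otimes_NL.
\]
Letting $d$ run through an approximate unit, we see that $x$ acts as zero on $X_\varphi\otimes_NL$.
This bimodule contains $K\otimes_NL$.
\end{proof}

Recall that a group $\Gamma$ with property (T) has a \emph{Kazhdan projection} in its full group $\C$-algebra.
In every unitary representation it acts as the projection onto the invariant vectors.

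\begin{lemma}\label{lem:Kazhdan}
Suppose that $A$ is generated by a subgroup $\Gamma\subset\mathcal U(A)$ with property \textup{(T)}.
Let $\alpha$ be an endomorphism of $A\otimes D$ that is homotopic to the identity.
\begin{enumerate}[(i)]
\item There is a unit vector $\xi\in X_\alpha$ with $g\xi=\xi g$ for all $g\in\Gamma$.
\item Every right finite $M$--$M$ bimodule that is weakly contained in $X_\alpha$ as an $A$--$M$ bimodule is a multiple of $L^2(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta\colon M\to fM_n(M)f$ be a normal unital $^*$-homomorphism, with $f\neq0$.
The map $g\mapsto g\otimes(\theta(g)^*)^{\op}$ is a unitary representation of $\Gamma$ in a corner of $A\mt M_n(M)^{\op}$.
Let $p_\theta$ be the image of the Kazhdan projection.
For an $A$--$M$ bimodule $X$, the element $p_\theta$ acts on the space $X^{1\times n}$ of rows as the projection onto
\[
V_\theta(X):=\{\xi\in X^{1\times n} : g\xi=\xi\theta(g)\text{ for all }g\in\Gamma\}.
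\]

Let $(\alpha_t)_{t\in[0,1]}$ be a homotopy from the identity to $\alpha$.
For $d\in D$, let $\kappa_t(d)$ be the operator on $(L^2(M)\otimes H)^{1\times n}$ given by
\[
(\alpha_t\otimes\id)(p_\theta\otimes d)\in(A\otimes D)\mt M_n(M)^{\op}.
\]
Each $\kappa_t$ is a $^*$-homomorphism on $D$, and it is nonzero exactly when $V_\theta(X_{\alpha_t})\neq0$.
Fix $d$ of norm one.
The function $t\mapsto\|\kappa_t(d)\|$ is continuous, and it takes values in $\{0,1\}$ because $D$ is simple.
So it is constant.
Since $X_{\id}$ is a nonzero multiple of $L^2(M)$, we conclude that
\begin{equation}\label{eq:constant}
V_\theta(X_\alpha)\neq0\quad\Longleftrightarrow\quad V_\theta(L^2(M))\neq0.
\end{equation}
Taking $\theta=\id_M$ proves (i).

For (ii), remove from the given bimodule the largest multiple of $L^2(M)$ that it contains.
Suppose that the remainder is nonzero, and write it as $K_\theta$.
The vector $f\in K_\theta^{1\times n}$ belongs to $V_\theta(K_\theta)$, so $p_\theta$ acts nontrivially on $K_\theta^{1\times n}$.
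Weak containment gives $V_\theta(X_\alpha)\neq0$.
By \eqref{eq:constant}, there is a nonzero vector in $V_\theta(L^2(M))$.
Its polar decomposition yields a nonzero partial isometry $v\in M_{1,n}(M)f$ with $gv=v\theta(g)$ for $g\in\Gamma$.
By normality, $xv=v\theta(x)$ for all $x\in M$.
Left multiplication by $v$ is then a nonzero bimodule map $K_\theta\to L^2(M)$.
As $L^2(M)$ is irreducible, $K_\theta$ contains a copy of it, which is a contradiction.
\end{proof}

We arrive at the homotopy rigidity theorem in its general form.

\begin{theorem}\label{thm:homotopy}
Let $A\subset M$ and $B\subset N$ be models generated by subgroups $\Gamma\subset\mathcal U(A)$ and $\Lambda\subset\mathcal U(B)$ with property \textup{(T)}.
Let $\varphi\colon A\otimes D\to B\otimes E$ and $\psi\colon B\otimes E\to A\otimes D$ be mutually inverse up to homotopy.
Assume one of the following.
\begin{enumerate}[(a)]
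\item Both models are monotracial and weakly complemented.
\item There are tracial states $\tau_D$ on $D$ and $\tau_E$ on $E$ such that $(\tau_N\otimes\tau_E)\circ\varphi$ is a multiple of $\tau_M\otimes\tau_D$, and $(\tau_M\otimes\tau_D)\circ\psi$ is a multiple of $\tau_N\otimes\tau_E$.
\end{enumerate}
Then $M$ and $N$ are stably isomorphic.
\end{theorem}

\begin{proof}
In case (b), take $H$ and $H'$ to be the GNS spaces of $\tau_D$ and $\tau_E$.
In case (a), any choice will do.
We first show that $X_\varphi$ contains a nonzero right finite $M$--$N$ bimodule.
By Lemma~\ref{lem:Kazhdan}(i), there is a unit vector $\xi\in X_{\psi\varphi}\subset X_\psi$ with $g\xi=\xi g$ for $g\in\Gamma$.
In particular, $\varphi\neq0$.

In case (a), let $\mu$ be the representation of $B\otimes E$ on $X_\psi$ given by $\psi$.
In the notation of Lemma~\ref{lem:transfer}, we have $v_g^*\xi=\xi g^{-1}$.
The right action of $M$ commutes with $\mu(B\otimes E)''$, so \eqref{eq:invariant} holds for $G=\Gamma$.

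In case (b), let $\mu$ be the given representation of $B\otimes E$ on $L^2(N)\otimes H'=L^2(N\vt E'')$.
Then $\mu_B$ extends to $N$ by $y\mapsto y\otimes1$.
The map $\varphi_A$ takes values in the tracial von Neumann algebra $N\vt E''$, so the unit vector $q_\varphi/\|q_\varphi\|_2$ satisfies \eqref{eq:invariant}.

In either case, Lemma~\ref{lem:transfer} gives a state on $q_\varphi\cN q_\varphi$ that is invariant under $\varphi_A(\Gamma)$.
By property (T) and Lemma~\ref{lem:Day}, there is a nonzero projection $e\leq q_\varphi$ of finite trace in $\cN$ that commutes with $\varphi_A(\Gamma)$, and hence with $\varphi_A(A)$.
The $^*$-homomorphism
\[
A\to e\cN e,\qquad a\mapsto\varphi_A(a)e,
\]
extends normally to $M$.
In case (a), this holds because $A$ is monotracial, so that the map preserves the normalised traces.
In case (b), the map $\varphi_A\colon A\to N\vt E''$ itself preserves the traces up to a positive scalar, and so already extends normally.
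Thus $K:=eX_\varphi$ is a nonzero right finite $M$--$N$ bimodule.

By symmetry, $X_\psi$ contains a nonzero right finite $N$--$M$ bimodule $L$.
By Lemma~\ref{lem:composition}, the right finite bimodule $K\otimes_NL$ is weakly contained in $X_{\psi\varphi}$.
By Lemma~\ref{lem:Kazhdan}(ii), it is a multiple of $L^2(M)$.
Lemma~\ref{lem:inverse} completes the proof.
\end{proof}

The theorems of the introduction now follow.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Part (ii) is Theorem~\ref{thm:homotopy}(a) together with Example~\ref{ex:groups}.

For (i), we check that $\Cr(\Lambda)$ is a monotracial, weakly complemented model.
The algebra $\Cr(\Lambda)\otimes E\cong\Cr(\Gamma)\otimes D$ is simple and not nuclear.
So $\Lambda$ is nontrivial and $\Cr(\Lambda)$ is simple.
It follows that $\Lambda$ is ICC and that $\Cr(\Lambda)$ is monotracial \cite{BKKO17}.

A group is weakly amenable exactly when its reduced $\C$-algebra has the completely bounded approximation property \cite[Section 12.3]{BO08}.
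This property passes from $\Cr(\Gamma)$ to $\Cr(\Gamma)\otimes D$, since $D$ is nuclear.
It then passes to $\Cr(\Lambda)$, whose identity map factors through $\Cr(\Lambda)\otimes E$ by cpc maps.
By Example~\ref{ex:groups}, $\Cr(\Lambda)$ is weakly complemented, and Theorem~\ref{thm:iso} applies.
Finally, $L(\Lambda)$ is full if $\Lambda$ is not inner amenable \cite{Eff75}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The first assertion is Theorem~\ref{thm:homotopy}(b) with $D=E=\Zo$.
The groups of \cite[Theorem 1.3]{CIOS23} are ICC groups $\Gamma$ with property (T) such that $L(\Gamma)^t\cong L(\Lambda)$, for any $t>0$ and any countable group $\Lambda$, forces $\Gamma\cong\Lambda$.
This gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
(i) We deform the trivial representation, as in Cuntz's proof of the $K$-amenability of free groups \cite{Cun83}.
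Let $A=\Cr(\mathbb F_n)$ with $2\leq n<\infty$, and consider the inclusion
\[
A\subset C:=C(\partial\mathbb F_n)\rtimes\mathbb F_n.
\]
The boundary action is amenable, so the full and reduced crossed products agree, and $C$ is unital, simple, separable and nuclear.
By Kirchberg's theorems \cite{KP00}, there is a unital embedding $j\colon C\to\Ot$, and $C\otimes\Ot\cong\Ot$.

Since $\mathcal U(\Ot)$ is connected and $\mathbb F_n$ is free, there is a pointwise continuous path of homomorphisms $w_t\colon\mathbb F_n\to\mathcal U(\Ot)$ with $w_0(g)=1$ and $w_1(g)=j(\lambda_g)$.
Fell's absorption principle gives a homotopy
\[
\delta_t\colon A\to A\otimes\Ot,\qquad\delta_t(\lambda_g)=\lambda_g\otimes w_t(g).
\]
The map $\delta_1$ extends to $C$, by sending $h\in C(\partial\mathbb F_n)$ to $1\otimes j(h)$.
Choose an isomorphism $\kappa\colon\Ot\otimes\Ot\to\Ot$, and put
\[
\alpha_t=(\id_A\otimes\kappa)\circ(\delta_t\otimes\id_{\Ot})\colon A\otimes\Ot\to A\otimes\Ot.
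\]
Unital endomorphisms of $\Ot$ are parametrised by $\mathcal U(\Ot)$, so they are all homotopic.
Hence $\alpha_0=\id_A\otimes\kappa(1\otimes\,\cdot\,)$ is homotopic to the identity.
On the other hand, $\alpha_1$ factors unitally through $C\otimes\Ot\cong\Ot$.
The composite in the other order is a unital endomorphism of $\Ot$, so it is also homotopic to the identity.
Thus $A\otimes\Ot$ is homotopy equivalent to $\Ot$.
Taking tensor products gives the same for products of free groups.

The stable isomorphism class of a tensor product of $k$ free group factors determines $k$ \cite{OP04}.
The reduced $\C$-algebras of products of nonabelian free groups are monotracial, and these groups are weakly amenable and not inner amenable.
By Example~\ref{ex:groups} and Theorem~\ref{thm:iso}, the algebra $\Cr(\Gamma)\otimes\Ot$ determines $k$.
The converse follows from $\Cr(\mathbb F_n)\otimes\Ot\cong\Cr(\mathbb F_2)\otimes\Ot$, which is proved in \cite{Naw26}.

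\smallskip
(ii) The groups $\Gamma_n$ are ICC and hyperbolic, and they have property (T).
The Cowling--Haagerup constant of $L(\Gamma_n)$ is $2n-1$ \cite{CH89}, and this constant is unchanged by amplification.
Now apply Theorem~\ref{thm:A}(ii).

\smallskip
(iii) By \cite{FR13}, every unitary fusion category is the category of all finite index bimodules of some $\mathrm{II}_1$ factor $M$ with separable predual.
Apply this to the category of finite-dimensional $\mathbb Z/3$-graded Hilbert spaces whose associator is a nontrivial class $\omega\in H^3(\mathbb Z/3,\mathbb T)\cong\mathbb Z/3$.
The factor $M^{\op}$ is the complex conjugate of $M$, so its bimodule category has associator $\bar\omega\neq\omega$.
Automorphisms of $\mathbb Z/3$ act trivially on $H^3(\mathbb Z/3,\mathbb T)$, so the two categories are inequivalent.
Hence $M$ and $M^{\op}$ are not stably isomorphic.

The group $\mathrm{Out}(M)$ is finite.
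Thus $\mathrm{Inn}(M)$ is a Borel subgroup of finite index in the Polish group $\mathrm{Aut}(M)$, and is therefore closed.
So $M$ is full, and by \cite[Theorem 2.1]{Con76} it has a model $A_0$ with spectral gap.

Every model of $M$ is contained in a simple monotracial one \cite{Bla78, Phi04}, and also in a weakly complemented one \cite[Section 3]{Kir93}.
Alternating between these gives models $A_0\subset A_1\subset\cdots$; let $A$ be the closure of their union.
Then $A$ is simple and monotracial, and it has spectral gap.
It is also weakly complemented, as one sees by taking a point-weak$^*$ cluster point of the ucp maps $M\to A_{2k}^{**}\subset A^{**}$.
The model $A^{\op}\subset M^{\op}$ has the same properties.
The algebra $A\otimes\Ot$ is unital, separable, simple and purely infinite.
By Theorem~\ref{thm:iso}, it is not isomorphic to its opposite $A^{\op}\otimes\Ot^{\op}$.
\end{proof}

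\begin{remark}\label{rem:final}
We close by comparing Theorem~\ref{thm:homotopy} with the main theorem of \cite{CDS25}.
In the nuclear monotracial case the associated $\mathrm{II}_1$ factor is always $\R$, and all the work goes into producing an isomorphism of $\C$-algebras.
Here the factor is itself an obstruction, and one that neither $KK$-theory nor traces can detect after tensoring with $\Ot$.
Our conclusion is in general weaker than that of \cite{CDS25}, since we reach an isomorphism of $\C$-algebras only through $\mathrm W^*$-superrigidity, as in Theorem~\ref{thm:B}.

For ICC hyperbolic groups, we do not know whether a stable isomorphism of $L(\Gamma)$ and $L(\Lambda)$ implies $\Cr(\Gamma)\otimes\Ot\cong\Cr(\Lambda)\otimes\Ot$.
By Theorem~\ref{thm:A}, a positive answer would make the stable isomorphism class of the group factor a complete invariant for these algebras.
It would also make homotopy equivalence and isomorphism coincide for those coming from groups with property (T).
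\end{remark}

\end{document}
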